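\documentclass[11pt,letterpaper,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\allowdisplaybreaks

\begin{document}
\title{The Largest Code Size for the AWGN Channel\\ up to a Stretched-Exponential Remainder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines the logarithm of the largest code size for the additive white Gaussian noise channel to within $\exp(-(n\min\{P,1\})^c)$, where $n$ is the blocklength, $P$ is the signal-to-noise ratio and $c>0$ is an absolute constant. The value is that of Shannon's random spherical code. The estimate holds for both average and maximal error probability. It is uniform over all $P$ under an equal power constraint, and over $P\le\sqrt n$ under a maximal power constraint. For equal power codes, the optimal average error probability is determined with a stretched-exponential relative error at every rate above the critical rate.
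\end{abstract}

\section{Introduction}
The additive white Gaussian noise (AWGN) channel adds an independent standard normal variable to each input symbol. At signal-to-noise ratio (SNR) $P$, its capacity is $\mathsf C(P)=\frac12\log(1+P)$ nats \cite{Sha48}. A finer description is given by $M^*(W^n,\eps,P)$, the size of the largest code of length $n$ with error probability at most $\eps$. Hayashi \cite{Hay} and Polyanskiy, Poor and Verd\'u \cite{PPV} found the second term in its expansion. Tan and Tomamichel \cite{TT} matched the third-order converse of \cite{PPV}, so that for average error probability
\begin{equation}\label{eq:TT}
\log M^*(W^n,\eps,P)=n\mathsf C(P)+\sqrt{n\mathsf V(P)}\,\Phi^{-1}(\eps)+\tfrac12\log n+O(1).
\end{equation}
Here $\mathsf V(P)=P(P+2)/(2(P+1)^2)$ and $\Phi$ is the standard normal distribution function. Whether \eqref{eq:TT} holds for maximal error probability is posed as an open question in \cite{Tan}.

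Later work has concentrated on the $O(1)$ term. Yavas, Kostina and Effros \cite{YKE} confined it to an interval whose length depends only on $P$. Taricco \cite{Tar} reduced this length to Euler's constant $\gamma_{\rm E}$. The lower end is the exact performance of random spherical codes, and the upper end is Shannon's cone-packing bound \cite{Sha59}. Taricco also reports a draft that lowers the upper end by $0.0529$ nats for equal power codes. Zlatanov \cite{Zla} found a gap of the same leading size between the two bounds when the SNR tends to infinity before the blocklength does.

We show that random coding gives the true value, with an error that is stretched-exponentially small and uniform in the SNR. The main tool is a comparison theorem for arbitrary sets of points on a sphere. Its proof deletes codewords at random and follows the best remaining decoding metric.

\section{Problem Setup and Definitions}
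Logarithms are natural, and $W^n(y|x)=(2\pi)^{-n/2}e^{-|y-x|^2/2}$. A code obeys the \emph{equal} power constraint if every codeword has $|x|^2=nP$, and the \emph{maximal} power constraint if every codeword has $|x|^2\le nP$. Its error probability is either \emph{averaged} or \emph{maximized} over the messages. This gives four versions of $M^*(W^n,\eps,P)$. Let $\eps^*_{\rm eq}(M)$ be the least average error probability of an equal power code of size $M$.

Let $y$ be uniform on the unit sphere of $\mathbb R^n$, and put $p(t)=\Pr(\ip xy>t)$ for a unit vector $x$. We use the standard bound $p(t)\le e^{-nt^2/2}$ for $t\ge0$ \cite{Ball}. The angle $\Theta$ between an input of energy $nP$ and the channel output satisfies
\begin{equation}\label{eq:cot}
\cot\Theta=(\sqrt{nP}+Z)/\chi_{n-1},
\end{equation}
where $Z$ is standard normal and $\chi_{n-1}$ is an independent chi variable. A code with $M$ independent codewords, uniform on the power sphere, has mean error probability
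\begin{equation}\label{eq:rc}
\eps_\rc(M)=1-\E\big[(1-p(\cos\Theta))^{M-1}\big]
\end{equation}
under maximum-likelihood decoding \cite{Sha59}. Define $\Lambda=\Lambda(n,\eps,P)$ by
\begin{equation}\label{eq:F}
F(\Lambda)=\eps,\qquad F(x):=1-\E\big[\exp(-e^xp(\cos\Theta))\big].
\end{equation}

For $M>2$, define $\tau\in(0,1)$, $N$ and $U$ by
\begin{equation}
p(\tau)=1/M,\qquad N=n\tau^2,\qquad U(t)=-\log(Mp(t)).
\end{equation}
The parameter $N$ is of order $\min\{n,\log M\}$. Given unit vectors $x_1,\dots,x_M$, write $t_i=\ip{x_i}y$ and call $u_i=U(t_i)$ the \emph{score} of $i$. Each score has density $e^{-u}/M$ on $(-\log M,\infty)$. Finally, let
\begin{equation}
\alpha(t)=\frac{(1-t^2)\sqrt P}{2t}\Big(\sqrt P\,t+\sqrt{Pt^2+4}\Big),\qquad 0<t<1.
\end{equation}
This function is decreasing and equals $1$ at $\tau_0=\sqrt{P/(1+P)}$.

\section{Main Results and Remarks}
The following three theorems hold with an absolute constant $c>0$.

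\begin{theorem}\label{thm:main}
Let $0<\eps<1$. If $n\min\{P,1\}$ exceeds a constant depending only on $\eps$, then
\begin{equation}\label{eq:main}
\big|\log M^*(W^n,\eps,P)-\Lambda(n,\eps,P)\big|\le\exp\big(-(n\min\{P,1\})^c\big).
\end{equation}
This holds for average and for maximal error probability. It holds for every $P$ under the equal power constraint, and for every $P\le\sqrt n$ under the maximal power constraint.
\end{theorem}

\begin{theorem}\label{thm:rate}
Let $\vartheta>0$. If $\vartheta\le\alpha(\tau)\le2-\vartheta$ and $N$ exceeds a constant depending only on $\vartheta$, then
\begin{equation}
0\le\eps_\rc(M)-\eps^*_{\rm eq}(M)\le\exp(-N^c)\min\{\eps_\rc(M),1-\eps_\rc(M)\}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:comp}
If $N$ exceeds an absolute constant, then for all unit vectors $x_1,\dots,x_M$ and all real $\ell$,
\begin{equation}\label{eq:comp}
\E\Big(\max_iu_i-\ell\Big)_+\le\int_\ell^\infty\big(1-e^{-e^{-v}}\big)\,dv+\exp(-N^c).
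\end{equation}
\end{theorem}

Some comments precede the proofs.
\begin{enumerate}
\item For fixed $P$, Appendix~\ref{app:exp} expands $\Lambda$. With $z=\Phi^{-1}(\eps)$, all four versions of $M^*$ therefore satisfy, for every $k$,
\begin{equation}\label{eq:exp}
\log M^*=n\mathsf C(P)+\sqrt{n\mathsf V(P)}\,z+\tfrac12\log n+\sum_{j=0}^{k-1}a_jn^{-j/2}+O(n^{-k/2}),
\end{equation}
where the $a_j$ are polynomials in $z$. The first is the random coding constant evaluated in \cite{YKE,Tar}:
\[
a_0=\frac{P^3+4P^2+6P+6}{6(1+P)^2(2+P)}z^2+\frac{P(5P+9)}{6(1+P)(2+P)}+\frac12\log\frac{2\pi P}{(1+P)^2}-\gamma_{\rm E}.
\]
This closes the gap in \cite{Tar} and answers the question in \cite{Tan}.

\item The SNR may depend on $n$. Theorem~\ref{thm:main} covers the wideband regime, where $P\to0$ and $nP\to\infty$. It also covers the limit $P\to\infty$ of \cite{Zla}, and shows that for large $n$ almost all of the gap found there is due to the converse. Some upper bound on $P$ is necessary under the maximal power constraint: for fixed $n$, the prelog is $n/2$ in the ball and $(n-1)/2$ on the sphere.

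\item For fixed $P$ and rate $R$ we have $\tau^2\to1-e^{-2R}$. The equation $\alpha=2$ gives the critical rate $R_{\rm cr}=\frac12\log\big(\frac12+\frac P4+\frac12\sqrt{1+P^2/4}\big)$. Theorem~\ref{thm:rate} thus applies to every $R>R_{\rm cr}$, on both sides of capacity.

\item The closest geometric result is that of Hoehner and Kur \cite{HK}. They showed that random caps are optimal partial coverings, up to $o(1)$, among antipodal families of $e^{o(\sqrt n)}$ caps. Cohn and de Courcy-Ireland \cite{CdC} proved that random configurations are asymptotically optimal for a range of Gaussian pair energies. When the dimension is unrestricted, the optimal code is the simplex, as shown by Mulgund \cite{Mul}. Several of our steps adapt known ideas. Identity \eqref{eq:der} is an analogue of Slepian's interpolation formula \cite{Sle}. Lemma~\ref{lem:neg} and Section~\ref{sec:poly} parallel the positivity principle and the overlap identities of spin glass theory \cite{Tal}. Section~\ref{sec:block} is in the spirit of Chen's method \cite{Chen}. Appendix~\ref{app:pos} uses the sign of an interpolation remainder, as in linear programming bounds \cite{CK}.

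\item The exponent $c$ given by the proof is small, and we have not optimized it. For fixed $P$ we expect the remainder in \eqref{eq:main} to be exponentially small in $n$. We do not prove this.
\end{enumerate}

\section{Proof of Theorem~\ref{thm:comp}}
We keep each codeword with probability $e^{-s}$ and raise all scores by $s$. For large $s$, \eqref{eq:comp} then follows from Jensen's inequality, with some slack $\Delta$. The derivative in $s$ splits into a part with a favorable sign and a small part that is nearly a polynomial. We bound the small part by a fraction of $\Delta$ for large $s$, and extrapolate this bound back to $s=0$.

Throughout this section and Appendices~\ref{app:neg} and \ref{app:pos}, $c$ and $C$ are positive absolute constants that may change from line to line, and $N$ is large. Put
\begin{gather*}
L=\lceil N^{c_*}\rceil,\qquad D=2L,\qquad s_0=4L,\qquad s_1=N^{1/4},\qquad\delta=e^{-2L},\\
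A=N^{1/100},\qquad K=(2D^2+1)A,\qquad\eta=N^{-1/10},\qquad\eta_1=N^{-1/50}.
\end{gather*}
We write $f\lesssim g$ for $f\le L^Cg$. The finitely many exponents $C$ that occur do not depend on $c_*$. We choose $c_*>0$ so small that each of these factors is at most $N^{1/1000}$. A quantity is \emph{negligible}, written $\mathrm{negl}$, if it is $O(N^Ce^{-3L})$.

By continuity we may assume that the $x_i$ are distinct, so ties have probability zero. Until the end of the section, $-\log L\le\ell\le L$. We shall twice use Lagrange interpolation at square nodes: for a polynomial $q$ of degree less than $D$,
\begin{equation}\label{eq:lag}
q(s)=\sum_{k=1}^Dc_k\,q(s+k^2z),\qquad c_k=\frac{2(-1)^{k-1}D!^2}{(D-k)!\,(D+k)!},\qquad|c_k|\le2.
\end{equation}

\subsection{Geometry Of The Scores}
Let $\varsigma=1-\tau^2$ and $m=1/U'=-p/p'$. Since $-p'(t)$ is proportional to $(1-t^2)^{(n-3)/2}$, a change of variables gives
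\begin{equation}\label{eq:m}
m(t)=\frac{1-t^2}2\int_0^\infty\frac{e^{-(n-1)v/2}\,dv}{\sqrt{1-(1-t^2)e^{-v}}}\le\frac{1-t^2}{(n-1)t},\qquad m'(t)=\frac{(n-3)t\,m(t)}{1-t^2}-1
\end{equation}
for $0<t<1$. The integral is holomorphic in the disc $|t-\tau|\le\tau\varsigma/10$, and there $m(t)=\frac{1-t^2}{nt}(1+O(1/N))$. Hence $T=U^{-1}$, which solves $T'=m(T)$, is holomorphic for $|u|\le cN$, with
\begin{equation}\label{eq:T}
T(u)=\tau+O\Big(\frac{\tau\varsigma|u|}N\Big),\qquad m(T(u))=\frac{\tau\varsigma}N\Big(1+O\Big(\frac{1+|u|}N\Big)\Big).
\end{equation}

The spherical gradient of a score is $\nabla u_i=(x_i-t_iy)/m(t_i)$. Let $v_i$ be $\nabla u_i/|\nabla u_i|^2$, multiplied by the constant that makes $|v_i|=1$ when $u_i=0$. By \eqref{eq:m}, $|v_i|$ is a decreasing function of $t_i\in(0,1)$. Define
\begin{equation}\label{eq:rho}
\rho_{ij}=\frac{\ip{v_i}{v_j}}{|v_j|^2}=\frac{m(t_i)}{m(t_j)}\,\frac{\ip{x_i}{x_j}-t_it_j}{1-t_i^2},\qquad r_{ij}=\frac{\ip{x_i}{x_j}-\tau^2}\varsigma .
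\end{equation}
Note that $r_{ij}\le1$ does not depend on $y$, and that $|\rho_{ij}|\le1$ if $t_i\ge t_j>0$. Call a score \emph{moderate} if its absolute value is at most $2N^{3/5}$. For moderate $u_i,u_j$, \eqref{eq:T} gives $|v_i|=1+o(1)$, $|\rho_{ij}|\le2$ and
\begin{equation}\label{eq:mod}
\rho_{ij}=r_{ij}+O(N^{-2/5}),\qquad\ip{v_i}{v_j}=r_{ij}+O(N^{-2/5}).
\end{equation}

Write $y=t_ix_i+\sqrt{1-t_i^2}\,e$ with $e\perp x_i$. Let $y^{i,z}$ be the point with the same $e$ at which $u_i$ is lower by $z$. The direction $e$ is independent of $u_i$, so
\begin{equation}\label{eq:shift}
\E f(y^{i,z})=e^{-z}\,\E f(y)
\end{equation}
whenever the values of $u_i$ involved stay above $-\log M$. Also $\frac d{dz}u_j(y^{i,z})=-\rho_{ij}$. If $u_i,u_j$ are moderate, then $|\ip{x_j}e|\le|x_i-x_j|=O(\sqrt\varsigma)$. The formula $t_j=t_i\ip{x_i}{x_j}+\sqrt{1-t_i^2}\ip{x_j}e$ then shows that $u_j(y^{i,\zeta})$ is holomorphic and $O(N)$ for $|\zeta|\le cN$. By Cauchy's estimate,
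\begin{equation}\label{eq:ray}
u_j(y^{i,\zeta})=u_j(y)-\rho_{ij}\zeta+O(|\zeta|^2/N).
\end{equation}

Negative correlations are rare in every code. The next lemma is proved in Appendix~\ref{app:neg}.

\begin{lemma}\label{lem:neg}
Let $\cZ$ be the event that some score exceeds $N^{3/5}$, or that $r_{ij}<-\eta$ for two indices with $u_i,u_j\ge-N^{3/5}$. Then $\Pr(\cZ)\le7\exp(-N^{3/5})$.
\end{lemma}

\subsection{Random Deletion Of Codewords}
For $0\le s\le s_1$, keep each index independently with probability $\theta=e^{-s}$, and put $w_i=u_i+s$. Let $(1)$ and $(2)$ be the kept indices with the two highest scores, a missing index having score $-\infty$. Define
\[
\Psi(s)=\E(w_{(1)}-\ell)_+,\qquad\Psi_\infty=\int_\ell^\infty(1-e^{-e^{-v}})\,dv .
\]
Differentiating the shift and the retention probability gives
\[
\Psi'(s)=\Pr(w_{(1)}>\ell)-\E\big[(w_{(1)}-\ell)_+-(w_{(2)}-\ell)_+\big].
\]
Fix the kept set. The bracket is the sum over kept $i$ of $f_i=(w_i-\max\{\ell,\max_{j\ne i}w_j\})_+$, where $j$ runs over kept indices. Integrating by parts against $e^{-u_i}$, with $e$ fixed, gives $\E f_i=\E\,\partial f_i/\partial u_i$. This derivative equals $1-\rho_{(1)(2)}\one\{w_{(2)}>\ell\}$ if $i=(1)$ and $w_i>\ell$, and vanishes otherwise. Thus
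\begin{equation}\label{eq:der}
\Psi'(s)=S(s):=\E\big[\rho_{(1)(2)};\,w_{(2)}>\ell\big].
\end{equation}
Let $S_0$ and $S_+$ be the contributions of $\cZ^c\cap\{|r_{(1)(2)}|\le\eta\}$ and $\cZ^c\cap\{r_{(1)(2)}>\eta\}$. By \eqref{eq:mod} and Lemma~\ref{lem:neg},
\begin{equation}\label{eq:split}
S=S_0+S_++\mathrm{negl},\qquad S_+\ge0.
\end{equation}

\subsection{The Slack In Jensen's Inequality}
Let $s_0\le s\le s_1$, and define $X(a)=e^{-a}\#\{j:u_j>-a\}$. Then $\E X(a)\le1$, with equality for $a\le\log M$.

Given $y$, relabel so that $u_1>u_2>\cdots$, and let $\nu$ be the number of indices with $w_k>\ell$. The numbers $\kappa_k=\theta^2(1-\theta)^{k-2}/|v_k|^2$, $k\le\nu$, are decreasing. Put $\kappa_{\nu+1}=0$ and $V_k=v_1+\dots+v_k$. Summation by parts gives
\begin{equation}\label{eq:psd}
S(s)=\E\sum_{i<k\le\nu}\kappa_k\ip{v_i}{v_k}=\frac12\E\sum_{k\le\nu}(\kappa_k-\kappa_{k+1})|V_k|^2-\frac12\E\sum_{k\le\nu}\kappa_k|v_k|^2 .
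\end{equation}
The subtracted term is at most $\theta^2\E\nu=\theta e^{-\ell}$. Hence $S(s)\ge-\mathrm{negl}$.

Next, $(1-\theta)^k\ge e^{-\theta k}-\theta^2k$ yields
\[
\Psi_\infty-\Psi(s)\ge\int_\ell^\infty\E\big[e^{-e^{-v}X(s-v)}-e^{-e^{-v}}\big]dv-\mathrm{negl}.
\]
Let $h(x)=\sqrt{1+x^2}-1$. This function is convex, $1$-Lipschitz and comparable to $\min\{x^2,|x|\}$. Subtracting the tangent at $X=1$ shows that the integrand is nonnegative, and is at least $c\,\E h(e^{-v}(X(s-v)-1))$ when $v\ge0$. Define
\[
\Delta=\Psi_\infty-\Psi(s_0)+\delta,\qquad\lambda=e^{-\ell_+},\qquad\Gamma=\Delta/\lambda^2,
\]
and note that $e^{-\ell}\le L\lambda$. Since $\Psi$ is nondecreasing on $[s_0,s_1]$ up to a negligible error, we obtain
\begin{equation}\label{eq:slack}
\Delta\ge\frac\delta2,\qquad\int_{s_0}^{s_1}|S|\le\Delta,\qquad\int_a^{a+1}\E h\big(\lambda(X(b)-1)\big)\,db\le C\Delta\quad(s_0\le a\le s_1/2).
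\end{equation}
For the last bound, take $s=a+\ell_++1$ and $v\in[\ell_+,\ell_++1]$. By the first bound, negligible terms are at most $\Delta/N$, and we absorb them accordingly.

For $b\in[a,a+1]$ we have $X(b)\ge X(a)/e$. Also $h(\lambda x)\ge\lambda^2h(x)$. So in the same range of $a$,
\begin{equation}\label{eq:dev}
\E\big[h(\lambda X(a));\,X(a)>10\big]\le C\Delta,\qquad\int_a^{a+1}\E h(X(b)-1)\,db\le C\Gamma.
\end{equation}

\subsection{The Derivative After Heavy Deletion}
The slack also controls positive correlations. The proof of the following lemma is in Appendix~\ref{app:pos}.

\begin{lemma}\label{lem:pos}
Let $A/2\le a\le2N^{1/20}$ and $\beta_i=e^{-a}\sum_jr_{ij}\one\{u_j>-a,\ r_{ij}>\eta\}$. Then
\[
\E\,e^{-a}\sum_{i:\,u_i>-a}\min\{\beta_i,\eta\}\lesssim\Gamma/A.
\]
\end{lemma}

Let $A\le s\le N^{1/20}$, $a=s-\ell$ and $y\notin\cZ$. For $i\le k\le\nu$, put $B_{ik}=\sum_{j\le k}\ip{v_i}{v_j}\one\{r_{ij}>\eta\}$. The omitted inner products are at most $2\eta$ in absolute value. Let $I=\{i\le k:B_{ik}\ge4\eta k\}$ and $V_I=\sum_{i\in I}v_i$. Then
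\[
\ip{V_I}{V_k}\ge\tfrac12\sum_{i\in I}B_{ik},\qquad|V_I|^2\le\tfrac32\sum_{i\in I}B_{ik}.
\]
The Cauchy--Schwarz inequality gives $\sum_{i\in I}B_{ik}\le6|V_k|^2$. Summing by parts as in \eqref{eq:psd}, we find
\[
S_+(s)\le6S(s)+\E[\mathcal R;\cZ^c]+\mathrm{negl},\qquad\mathcal R=\sum_{k\le\nu}(\kappa_k-\kappa_{k+1})\sum_{i\le k}\min\{B_{ik},4\eta k\}.
\]
We bound each minimum either by $4\eta k$ or by its value at $k=\nu$. As $\theta\nu=e^{-\ell}X(a)$, this gives
\[
\mathcal R\le C\eta\min\{1,e^{-2\ell}X(a)^2\},\qquad\mathcal R\le Ce^{-2\ell}e^{-a}\sum_{i\le\nu}\min\{\beta_i,\eta X(a)\}.
\]
On $\{X(a)>10\}$ use the first bound and \eqref{eq:dev}. On the complement use the second bound and Lemma~\ref{lem:pos}. The result is $\E[\mathcal R;\cZ^c]\lesssim\Delta/A$. By \eqref{eq:split}, $S_++|S_0|\lesssim|S|+\Delta/A$. Since $K\lesssim A$, \eqref{eq:slack} now gives
\begin{equation}\label{eq:deep}
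\int_A^{2K}(S_++|S_0|)\lesssim\Delta.
\end{equation}

\subsection{A Block Of Leading Codewords}\label{sec:block}
From now on $0\le s\le K$, and $k_0=L^2$. Consider the kept indices with $w_i>\ell-2$, retaining only the highest $k_0$ if there are more. Let $\chi(s)$ be the probability that two of them have $r_{ij}>\eta_1$. Thin the code further, keeping each index with probability $1/k_0$. Such a pair becomes the leading pair with probability at least $1/(ek_0^2)$, and its new values of $w$ exceed $\ell$. Therefore
\begin{equation}\label{eq:chi}
\chi(s)\lesssim\eta_1^{-1}S_+(s+\log k_0)+\mathrm{negl}.
\end{equation}

For $k\le k_0$, let $\mathcal A_k$ be the event that at least $k$ kept indices have $w_i>\ell-2+k/k_0$. Suppose $\mathcal A_k$ occurs, but neither $\cZ$ nor the event defining $\chi(s)$ does. Let $i$ be any of the $k$ highest kept indices. Passing to $y^{i,5L}$ changes the other $k-1$ scores by at most $10L\eta_1\le1/k_0$. So $\mathcal A_{k-1}$ holds at $y^{i,5L}$ even without the index $i$. Sum over $i$, apply \eqref{eq:shift}, and use that $i$ is kept independently of the other indices. With $a=s+5L+2-\ell$, we get
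\begin{align*}
\Pr(\mathcal A_k)&\le\chi(s)+\Pr(\cZ)+\frac{e^{2-\ell}}k\,\E[X(a);\mathcal A_{k-1}]\\
&\le\chi(s)+\Pr(\cZ)+\frac{CL}k\big(\Pr(\mathcal A_{k-1})+\Delta\big).
\end{align*}
In the second line we used \eqref{eq:dev} on the event $\lambda X(a)>10$. Iterating over $k_0/2\le k\le k_0$ gives $\Pr(\mathcal A_{k_0})\le C(\chi(s)+\Delta)$.

Let $\pi$ be the continuous function, supported on $[\ell-1,\ell+10L+1]$, defined as follows. It equals $(e^{10L(w-\ell+1)}-1)/(e^{10L}-1)$ on $[\ell-1,\ell]$, equals $1$ on $[\ell,\ell+10L]$, and is linear on the last unit interval. Then
\begin{equation}\label{eq:pi}
\pi'=b\pi+\pi_0,\qquad b=10L\,\one_{(\ell-1,\ell)},\qquad\E\sum_j\theta|\pi_0(w_j)|=\int|\pi_0(w)|e^{-w}dw=\mathrm{negl}.
\end{equation}
Form the \emph{block} by including each kept index $j$ independently with probability $\pi(w_j)$. Call a set of indices \emph{good} if it has at most $k_0$ elements and $|r_{ij}|\le\eta_1$ for all distinct $i,j$ in it. The bound on $\Pr(\mathcal A_{k_0})$ shows that
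\begin{equation}\label{eq:good}
\Pr(\text{the block is not good})\le C(\chi(s)+\Delta).
\end{equation}

\subsection{Polynomial Approximation Of The Derivative}\label{sec:poly}
Let $J$ be a good set of size $k$, with Gram matrix $G$. Put $t=(t_j)_{j\in J}$ and $R=G-tt^{\mathsf T}$. For moderate scores, real or complex, the entries of $R/\varsigma-\mathrm{Id}$ are $O(\eta_1)$, and $k\eta_1=o(1)$. We may therefore use as coordinates the scores $u_J$ and the direction $e$ of the component of $y$ orthogonal to all $x_j$, $j\in J$. The direction $e$ is uniform and independent of $u_J$. The density $q_J$ of $u_J$ is proportional to $(1-t^{\mathsf T}G^{-1}t)^{(n-k-2)/2}\prod_jm(t_j)$. Write $\partial_j=\partial/\partial u_j$ in these coordinates. For $j\in J$ and $l\notin J$, differentiation and \eqref{eq:m} give
\begin{align*}
\sigma^J_j&:=1+\partial_j\log q_J=m(t_j)\Big[\frac{(n-3)t_j}{1-t_j^2}-(n-k-2)(R^{-1}t)_j\Big],\\
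\gamma^J_{jl}&:=\partial_ju_l=\frac{m(t_j)}{m(t_l)}\sum_{i\in J}(R^{-1})_{ji}\big(\ip{x_i}{x_l}-t_it_l\big).
\end{align*}
Both are holomorphic functions of the moderate scores. By \eqref{eq:T}, $\sigma^J_j=O(k\eta_1)$, and $\gamma^J_{jl}=O(\eta_1)$ if $J+l:=J\cup\{l\}$ is good. If $J+l$ is not good, we still have $\gamma^J_{jl}=O(1)$ at real points where $u_l$ is moderate.

A \emph{test function} is a bounded measurable function $f(J,w_J;s)$, defined for $w_J\in(\operatorname{supp}\pi)^J$, that vanishes unless $J$ is good and is holomorphic in $s$ on a disc about $0$. The radius of the disc will lie in $[\sqrt N/2,\sqrt N]$. Let $\|f\|$ be its supremum norm. Its expected value at the block is
\[
[f]_s=\sum_J\iint f\,\prod_{j\in J}\pi(w_j)\;\theta^{|J|}q_J(w_J-s)\,H_J\,dw_J\,de,\qquad H_J=\prod_{l\notin J}\big(1-\theta\pi(w_l)\big).
\]
We differentiate with $w_J$ and $e$ fixed, so no smoothness of $f$ in $w_J$ is needed. The factor $\theta^{|J|}q_J$ has logarithmic derivative $-\sum_j\sigma^J_j$, and
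\[
\frac{dH_J}{ds}=\sum_{l\notin J}\theta\Big[\pi(w_l)-\pi'(w_l)+\pi'(w_l)\sum_{j\in J}\gamma^J_{jl}\Big]H_{J+l}.
\]
When $I=J+l$ is good, we pass to the coordinates of $I$ and integrate the term $\pi-\pi'$ by parts:
\[
\int(\pi-\pi')(w_l)\,q_IH_I\,dw_l=\int\pi(w_l)\,q_I\Big[\sigma^I_lH_I-\sum_{i\notin I}\theta\pi'(w_i)\gamma^I_{li}H_{I+i}\Big]dw_l .
\]
By \eqref{eq:pi}, replacing every remaining $\pi'$ by $b\pi$ costs $\|f\|\cdot\mathrm{negl}$. The terms in which $J+l$ or $I+i$ is not good are then bounded in total by $L^C\|f\|$ times the probability in \eqref{eq:good}, since each block arises in at most $(k_0+2)^2$ ways. The other terms add up to $[\partial_sf+\mathcal Lf]_s$, where for good $I$
\[
\mathcal Lf(I)=-f(I)\sum_{j\in I}\sigma^I_j+\sum_{l\in I}f(I-l)\Big[\sigma^I_l+b(w_l)\!\!\sum_{j\in I-l}\!\!\gamma^{I-l}_{jl}\Big]-\sum_{\substack{l,i\in I\\ l\ne i}}f(I-l-i)\,b(w_i)\gamma^{I-i}_{li}.
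\]
Thus $\mathcal Lf$ is a test function with $\|\mathcal Lf\|\lesssim\eta_1\|f\|$. The function $[f]_s$ is absolutely continuous, and almost everywhere
\begin{equation}\label{eq:step}
\Big|\frac d{ds}[f]_s-[\partial_sf+\mathcal Lf]_s\Big|\lesssim\|f\|\,(\chi(s)+\Delta).
\end{equation}

Let $f_1=\rho_{ij}$ if $J$ is good, $i$ and $j$ are its highest and second highest elements, $w_j>\ell$ and $|r_{ij}|\le\eta$. Let $f_1=0$ otherwise. By \eqref{eq:T} and \eqref{eq:rho}, this is a test function on $|s|\le\sqrt N$ with $\|f_1\|\le2\eta$. By \eqref{eq:good},
\[
|S_0(s)-[f_1]_s|\le C\eta(\chi(s)+\Delta).
\]
Put $f_{j+1}=\partial_sf_j+\mathcal Lf_j$ for $j\le D$, reducing the radius by $\sqrt N/(2D)$ at each step. Cauchy's estimate gives
\[
K\|f_{j+1}\|\le K\big(2D/\sqrt N+L^C\eta_1\big)\|f_j\|\le N^{-1/200}\|f_j\|.
\]
Let $q(s)=\sum_{j=0}^{D-1}[f_{j+1}]_0\,s^j/j!$. Integrating \eqref{eq:step} repeatedly, we get for $s\le K$
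\[
|[f_1]_s-q(s)|\lesssim K^D\|f_{D+1}\|+\sum_{j=1}^DK^{j-1}\|f_j\|\int_0^K(\chi+\Delta).
\]
The first term is negligible, and $\sum_jK^{j-1}\|f_j\|=O(\eta)$. Using \eqref{eq:chi} and $K\le1/\eta_1$, we conclude that
\begin{equation}\label{eq:poly}
\mathcal J:=\int_0^K|S_0-q|\lesssim\frac{\eta K}{\eta_1}\Big(\Delta+\int_0^{2K}S_+\Big).
\end{equation}

\subsection{Extrapolating To The Original Code}
Let $B=\int_0^{s_0}S_+\ge0$. Average \eqref{eq:lag} over $z\in[A,2A]$ and use \eqref{eq:deep}. For $0\le s\le A$ this gives
\begin{equation}\label{eq:extra}
|q(s)|\le\frac{2D}A\int_A^K|q|\lesssim\frac{\Delta+\mathcal J}A.
\end{equation}
In particular $\int_0^A|S_0|\lesssim\Delta+\mathcal J$. On $[s_0,A]$ we have $S_+\le|S|+|S_0|+\mathrm{negl}$. Hence \eqref{eq:slack} and \eqref{eq:deep} give $\int_0^{2K}S_+\lesssim B+\Delta+\mathcal J$. Since $\eta K/\eta_1\lesssim N^{-7/100}$, \eqref{eq:poly} implies $\mathcal J\le N^{-1/20}(B+\Delta)$. Applying \eqref{eq:extra} again,
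\[
\int_0^{s_0}|S_0|\le\mathcal J+\frac{L^C}A(\Delta+\mathcal J)\le\frac{B+\Delta}2.
\]
By \eqref{eq:der} and \eqref{eq:split},
\[
\Psi_\infty-\Psi(0)=\Delta-\delta+B+\int_0^{s_0}S_0+\mathrm{negl}\ge-2\delta.
\]
This proves \eqref{eq:comp} with error $2\delta$ for $-\log L\le\ell\le L$. For $\ell>L$, its left side is at most $e^{-L}$ by the union bound. Lowering $\ell$ below $-\log L$ adds at most $\int_{-\infty}^{-\log L}e^{-e^{-v}}dv\le e^{-L}/L$ to the error. So \eqref{eq:comp} holds for all $\ell$, with error $e^{-L}$.\qed

\section{Proofs of Theorems~\ref{thm:rate} and \ref{thm:main}}
Multiplicative constants may now depend on $\vartheta$ or $\eps$. The exponents of $N$ remain absolute.

\subsection{Error Probability Of Equal Power Codes}
Define
\[
g(t)=e^{-nP/2}\,\E\,e^{\sqrt{nP}\,t\chi_n},\qquad\psi(u)=g(T(u))/M,\qquad\omega=\psi'>0.
\]
Integrating in polar coordinates shows that the code $\{\sqrt{nP}x_i\}$ is decoded correctly with probability $\E\psi(\max_iu_i)$. It also shows that the score $U(\cos\Theta)$ of the transmitted codeword has density $\psi(u)e^{-u}$. Restricting this score to $[0,1]$ in \eqref{eq:rc} gives
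\begin{equation}\label{eq:low}
\min\{\eps_\rc,1-\eps_\rc\}\ge c\,\psi(0).
\end{equation}

We have $g'/g=\sqrt{nP}\,\bar r$, where $\bar r$ is the mean of the density proportional to $r^{n-1}e^{-r^2/2+\sqrt{nP}tr}$ on $r>0$. This density is $1$-strongly log-concave, so its variance is at most $1$. By integration by parts, its second moment is $n+\sqrt{nP}\,t\bar r$. Hence $n-1\le\bar r^2-\sqrt{nP}\,t\bar r\le n$. Together with \eqref{eq:m}, this gives
\begin{equation}\label{eq:slope}
\frac{\psi'(u)}{\psi(u)}\le\frac n{n-1}\alpha(T(u))\quad(u\ge0),\qquad\frac{\psi'(u)}{\psi(u)}=\alpha(T(u))\big(1+O(1/N)\big)\quad(|u|\le cN).
\end{equation}
Thus $\omega(v)\le2\psi(0)e^{(2-\vartheta/2)v}$ for $v\ge0$. Since $g$ is log-convex, $\omega'/\omega\ge\psi'/\psi+m'(T)$. On $[-L,L]$ we have $m'(T)=O(1/N)$, so $\omega$ is increasing there.

The error probability of the code equals $\eps_\rc+\int_{-\log M}^\infty\omega(v)d(v)\,dv$, where
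\[
d(v)=\Pr(\max_iu_i\le v)-(1-e^{-v}/M)^M.
\]
The union bound gives $-\min\{e^{-2v},e^{-e^{-v}}\}\le d(v)\le e^{-v}$. Theorem~\ref{thm:comp}, in the form just proved, gives $\int_\ell^\infty d\ge-e^{-L}$.

Let $\tilde\omega(v)=\omega(\min\{v,L/4\})\one\{v\ge-\log L\}$. This function is a positive mixture of increasing steps, so $\int\tilde\omega d\ge-\omega(L/4)e^{-L}$. Treating $v<-\log L$, $L/4<v\le L$ and $v>L$ separately, we also get
\[
\int(\omega-\tilde\omega)d\ge-\psi(0)e^{-L}-\int_{L/4}^\infty\omega(v)e^{-2v}dv-\omega(L/4)e^{-L}.
\]
Hence $\eps^*_{\rm eq}\ge\eps_\rc-C\psi(0)e^{-\vartheta L/8}$. Theorem~\ref{thm:rate} follows from \eqref{eq:low}, with any $c<c_*$.\qed

\subsection{Moving Codewords To The Power Sphere}
\begin{lemma}\label{lem:ball}
Let $n$ be large, $P\le\sqrt n$ and $\log M\le n^2$. Every maximal power code of size $M$ has average error probability at least $\eps^*_{\rm eq}(M)-\exp(-n^{1/4})$.
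\end{lemma}
\begin{IEEEproof}
Here the $x_i$ are the codewords themselves and $y\in\mathbb R^n$. Put $\beta=\exp(n^{1/3})$, $z_i=y-x_i$ and
\[
W_i=W^n(y|x_i),\qquad\mathcal W=\Big(\sum_iW_i^\beta\Big)^{1/\beta},\qquad\mu_i=(W_i/\mathcal W)^\beta,\qquad\Sigma=\int\mathcal W\,dy.
\]
Then $\Sigma$ is smooth in the codewords, and $\Sigma/M$ lies between the probability of correct maximum-likelihood decoding and $M^{1/\beta}$ times that probability. The identities $\sum_j\nabla_{x_j}\Sigma=0$ and $\int\nabla_y(\mathcal W\mu_i)\,dy=0$ give, respectively,
\[
\nabla_{x_i}\!\cdot\!\nabla_{x_i}\Sigma=(\beta-1)\sum_{j\ne i}\int\mathcal W\mu_i\mu_j\ip{z_i}{z_j}\,dy,\qquad\nabla_{x_i}\Sigma=(\beta-1)\sum_{j\ne i}\int\mathcal W\mu_i\mu_j(z_j-z_i)\,dy.
\]
So the operator $\mathcal G_i=\nabla_{x_i}\!\cdot\!\nabla_{x_i}+x_i\cdot\nabla_{x_i}$ satisfies
\[
\mathcal G_i\Sigma=(\beta-1)\sum_{j\ne i}\int\mathcal W\mu_i\mu_j\Big[\Big(|z_j|^2+\ip{x_j}{z_j}-\frac n2\Big)+\Big(\frac n2-\ip{x_i}{z_i}\Big)\Big]dy.
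\]
We have $\mathcal W\mu_i\le W_i$ and $\sum_i\mu_i=1$. Under standard Gaussian noise, the negative part of each expression in parentheses has mean at most $e^{-c\sqrt n}$, because $|x_i|^2\le n^{3/2}$. Therefore $\sum_i(\mathcal G_i\Sigma)_-\le\beta Me^{-c\sqrt n}$ for every maximal power code.

Let the codewords follow independent diffusions with generators $\mathcal G_i$, each stopped on the power sphere. The drift of $|x_i|^2$ is at least $2n$, so the mean stopping time is at most $P/2$ from any starting point. By the Markov property, a stopping time exceeds $kP$ with probability at most $2^{-k}$. The last of the $M$ stopping times thus has mean $O(P\log M)$. By It\^o's formula, $\E\Sigma/M$ decreases by at most $Cn^3\beta e^{-c\sqrt n}$. The final code has equal power, and $M^{1/\beta}=1+O(n^2/\beta)$. The lemma follows.
\end{IEEEproof}

\subsection{The Slope Of The Random Coding Curve}
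Let $\bar N=n\min\{P,1\}$, which is comparable to $n\tau_0^2$. By \eqref{eq:cot}, the variable $\sqrt{\bar N}(\cot\Theta/\sqrt P-1)$ is bounded in probability, uniformly in $n$ and $P$. By \eqref{eq:T}, the same holds for $\bar N^{-1/2}\log(p(\cos\Theta)/p(\tau_0))$. It follows that $\Lambda=-\log p(\tau_0)+O(\sqrt{\bar N})$.

Now let $M$ be any real number with $|\log M-\Lambda|\le1$. Then $\tau=\tau_0+O(\tau\varsigma/\sqrt N)$, and $N$ is comparable to $\bar N$. A window $|u|\le C\sqrt N$ carries at least half of the mass of the density $\psi(u)e^{-u}$. On this window $\alpha(T(u))=1+O(N^{-1/2})$, so by \eqref{eq:slope} the density varies by a bounded factor. Hence $\psi(0)\ge cN^{-1/2}$, and
\begin{equation}\label{eq:Fslope}
F'(\log M)=\int\psi(u)e^{-2u}e^{-e^{-u}}du\ge cN^{-1/2},\qquad\eps_\rc(M)=F(\log M)+O(1/M).
\end{equation}
The second statement holds because $|(1-p)^{M-1}-e^{-Mp}|\le C/M$ on $[0,1]$. Note also that $M\ge e^{N/2}$.

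\subsection{Maximal Error Probability And Conclusion}
Take an integer $M$ in the range above, and a random spherical code of that size. Given the code, let $\eps_1$ be the error probability of the first message. Let $y,y'$ be the directions of two independent outputs for this message. Let $\mathcal C,\mathcal C'$ be the caps centered at $y,y'$ whose boundaries pass through the direction $x_1$ of its codeword. Decoding is correct when the cap contains no other codeword. Writing $|\cdot|$ for normalized measure, we get
\[
\operatorname{Var}\eps_1=\E\Big[(1-|\mathcal C\cup\mathcal C'|)^{M-1}-\big((1-|\mathcal C|)(1-|\mathcal C'|)\big)^{M-1}\Big]\le\E\min\{1,M|\mathcal C\cap\mathcal C'|\}.
\]
Fix a small absolute constant $\xi>0$. Outside an event of probability $e^{-cN}$, both $\ip{x_1}y$ and $\ip{x_1}{y'}$ are within $\xi\tau\varsigma$ of $\tau$, and the components of $y,y'$ orthogonal to $x_1$ make an angle with cosine at most $\xi$. Then $|y+y'|^2\le4-2\varsigma+C\xi\varsigma$. Every point of $\mathcal C\cap\mathcal C'$ therefore has inner product at least $\tau(1+\varsigma/10)$ with $(y+y')/|y+y'|$. By \eqref{eq:T}, $M|\mathcal C\cap\mathcal C'|\le e^{-cN}$.

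Thus $\operatorname{Var}\eps_1\le2e^{-cN}$. By Chebyshev's inequality, with a smaller $c$, some code has at least $M(1-e^{-cN})$ messages whose error probabilities are at most $\eps_\rc(M)+e^{-cN}$. Discarding the other messages does not increase these probabilities.

Finally, let $\zeta=\frac12\exp(-\bar N^{c_*/2})$. For $M=\lfloor e^{\Lambda-\zeta}\rfloor$, \eqref{eq:Fslope} shows that the remaining code has maximal error probability less than $\eps$. It has equal power and at least $e^{\Lambda-2\zeta}$ messages. This proves the lower bound in \eqref{eq:main} for all four versions. For $M=\lceil e^{\Lambda+\zeta}\rceil$, Theorem~\ref{thm:rate} with exponent $3c_*/4$, Lemma~\ref{lem:ball} and \eqref{eq:Fslope} show that every admissible code has average error probability greater than $\eps$. The same holds for larger codes, since one may discard their worst messages. Theorem~\ref{thm:main} follows.\qed

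\appendices
\section{Proof of Lemma~\ref{lem:neg}}\label{app:neg}
Put $\epsilon=\exp(-N^{0.6})$. Some score exceeds $N^{0.6}$ with probability at most $\epsilon$. Call a pair \emph{negative at $y$} if $r_{ij}<-\eta$ and $|u_i|,|u_j|\le N^{0.6}$. For such a pair, $t_i$ and $t_j$ equal $\tau+O(\tau\varsigma N^{-0.4})$.

Let $\kappa=\varsigma N^{-0.15}$ and $y'=\sqrt{1-\kappa}\,y+\sqrt\kappa\,e$, where $e$ is a uniform unit vector orthogonal to $y$. The pair $(y,y')$ is exchangeable. Define
\[
I(y')=\big\{i:\ |\ip{x_i}{y'}-\tau(1-\kappa/2)|\le C\tau\varsigma N^{-0.275}\big\}.
\]
If there is a negative pair at $y$, select one as a function of $y$. By the cap bound, outside an event of probability $4\epsilon$, both of its members satisfy $|\ip{x_i}e|\le2N^{0.3}\sqrt{(1-t_i^2)/n}$. They then belong to $I(y')$. By \eqref{eq:T} and Markov's inequality, outside an event of probability $\epsilon$,
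\begin{equation}\label{eq:list}
\log|I(y')|\le\tfrac12N^{0.85}+O(N^{0.725}).
\end{equation}

Condition on a point $y'$ satisfying \eqref{eq:list}. Then $y=\sqrt{1-\kappa}\,y'+\sqrt\kappa\,e'$, with $e'$ uniform and orthogonal to $y'$. Let $i,j\in I(y')$ have $r_{ij}<-\eta$. The projection of $x_i+x_j$ orthogonal to $y'$ has squared length at most $2\varsigma(1-\eta+O(N^{-0.15}))$. For the pair to be negative at $y$, we need
\[
\ip{x_i+x_j}{e'}\ge2\tau\sqrt\kappa\,\big(1-O(N^{-0.125})\big).
\]
By the cap bound, this has probability at most $\exp(-N^{0.85}(1+\eta)+O(N^{0.725}))$. Since $\eta N^{0.85}=N^{0.75}$, the sum over all pairs in $I(y')$ is less than $\epsilon$. The four contributions add up to at most $7\epsilon$.\qed

\section{Proof of Lemma~\ref{lem:pos}}\label{app:pos}
Let $\bar X(a)=\int_a^{a+1}X(b)\,db$. By \eqref{eq:dev} and convexity, for $s_0\le a'\le s_1/2$ and any event $\mathcal D$,
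\begin{equation}\label{eq:bar}
\E h(\bar X(a')-1)\le C\Gamma,\qquad\E[\bar X(a');\mathcal D]\le2\Pr(\mathcal D)+C\Gamma.
\end{equation}
Define $\E_a[f_i]=\E\sum_if_i(y)\int_a^{a+1}e^{-b}\one\{u_i>-b\}\,db$. By \eqref{eq:shift},
\begin{equation}\label{eq:tag}
\E_a[f(y^{i,z})]=\E[\bar X(a+z)f(y)].
\end{equation}
Indices with $u_i>\sqrt N$ have negligible $\E_a$-mass, and all integrands of $\E_a$ below are $O(D^2)$. So in pointwise estimates we may assume $-a-1<u_i\le\sqrt N$.

Put $b_i(r)=e^{-a}\#\{j:u_j>-a,\ r_{ij}>r\}$ and $\eta_2=80L/A$. Then
\[
\min\{\beta_i,\eta\}\le\min\{b_i(\eta_2),\eta\}+\eta_2\min\{b_i(\eta),1\}.
\]
It therefore suffices to prove
\begin{equation}\label{eq:two}
\E_a\min\{b_i(\eta_2),\eta\}\le C\eta\Gamma,\qquad\E_a\min\{b_i(\eta),1\}\lesssim\Gamma.
\end{equation}

\emph{Large correlations.} Raise $u_i$ by $A/4$. A score counted by $b_i(\eta_2)$ increases at rate at least $\eta_2/2$ while it is moderate, so it ends above $-a+10L$. Hence $b_i(\eta_2)$ is at most $e^{1-10L}$ times the value of $\bar X(a-10L)$ at $y^{i,-A/4}$. It is negligible unless that value exceeds $2$. By \eqref{eq:bar} and \eqref{eq:tag}, this exception has $\E_a$-mass at most $C\Gamma$. This proves the first bound in \eqref{eq:two}.

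\emph{A smooth count.} Define
\[
\varphi(u)=\frac1{\sqrt{2\pi}L^2}\exp\Big(u-\frac{(u+a)^2}{2L^4}\Big),\qquad\tilde X=\sum_j\varphi(u_j)=\int X(b)\,e^b\varphi'(-b)\,db.
\]
The kernel $e^b\varphi'(-b)$ is the $\mathcal N(a,L^4)$ density times $1+(b-a)/L^4$. It has integral $1$, is positive for $|b-a|\le L^4/2$, and has negligible absolute mass elsewhere. So \eqref{eq:dev} gives $\E h(\tilde X-1)\lesssim\Gamma$.

Call $|u+a|\le L^4/2$ the \emph{window}. Let $\mathfrak e(u)=\min\{1,e^u,e^{2u+N}\}$ and $\mathcal E=\sum_j\mathfrak e(u_j)$, so that $\E\mathcal E\le N+2$. In the window, $\varphi\le\mathfrak e$. Outside it, since $a\ge3L^4$,
\begin{equation}\label{eq:out}
\exp\big(u-(u+a)^2/(3L^4)\big)\le e^{-L^4/12}\,\mathfrak e(u).
\end{equation}

\emph{The sign of the remainder.} Let $z_k=k^2L/\eta$ for $0\le k\le D$, so that $z_D\le N^{1/8}$. Put $\cQ f=f(0)-\sum_{k=1}^Dc_kf(z_k)$. Fix $i$ and $y$, and write $u_j(z)=u_j(y^{i,z})$ and $f_j(z)=\varphi(u_j(z))$. We claim that for every $j$,
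\begin{equation}\label{eq:sign}
\cQ f_j\ge-e^{-9L}\sum_{k=0}^D\mathfrak e(u_j(z_k)).
\end{equation}
Moderate scores move at speed at most $2$. If $|u_j(0)|>\sqrt N$, every $u_j(z_k)$ is therefore outside the window, and \eqref{eq:out} gives the claim. Otherwise, by \eqref{eq:ray}, $u_j(z)$ is within $o(1)$ of an affine function on $[0,z_D]$. Thus $\mathfrak e(u_j(z))$ is at most twice the sum in \eqref{eq:sign}. Since $D$ is even, the Lagrange remainder formula gives $\cQ f_j=f_j^{(D)}(z)\,z_1\cdots z_D/D!$ for some $z\in[0,z_D]$. So it is enough to show that
\begin{equation}\label{eq:need}
f_j^{(D)}(z)\ge-D!\,z_D^{-D}e^{-10L}\,\mathfrak e(u_j(z)).
\end{equation}

If $u_j(z)$ is outside the window, \eqref{eq:need} follows from \eqref{eq:ray}, \eqref{eq:out} and Cauchy's estimate on a circle of radius $1$. If it is inside, let $\mu=\rho_{ij}(1-(u_j(z)+a)/L^4)$, with $\rho_{ij}$ evaluated at $y^{i,z}$. By \eqref{eq:ray}, for complex $|\zeta|\le\sqrt N$,
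\[
f_j(z+\zeta)=f_j(z)\,e^{-\mu\zeta}\exp\big(O(|\zeta|^2/N+\mu^2|\zeta|^2/L^4)\big).
\]
The last factor is bounded on the disc of radius $\varrho=\min\{\sqrt N,L^2/|\mu|\}$. Leibniz's rule and Cauchy's estimate give
\[
\Big|\frac{f_j^{(D)}(z)}{f_j(z)}-\mu^D\Big|\le C\sum_{k=1}^D(D/\varrho)^k|\mu|^{D-k}.
\]
If $|\mu|\ge L^2/\sqrt N$, the right side is $O(\mu^D/L)$, so $f_j^{(D)}(z)>0$. Otherwise $|f_j^{(D)}(z)|\le C(L^2/\sqrt N)^Df_j(z)$, and $z_DL^2/\sqrt N\le N^{-1/4}$. In both cases \eqref{eq:need} holds, which proves \eqref{eq:sign}.

\emph{Small correlations.} Suppose $r_{ij}>\eta$ and $0<u_j(0)+a\le L^2$. Then $u_j(z_k)\le u_j(0)-L/2$ for $k\ge1$, so
\[
\cQ f_j\ge(1-4De^{-L/2})f_j(0)\ge cL^{-2}e^{-a}.
\]
Indices with $u_j(0)+a>L^2$ contribute at most $e^{-L^2}\mathcal E(y)$ to $b_i(\eta)$. Summing over all $j$ gives
\[
cL^{-2}b_i(\eta)\le\cQ\big[\tilde X(y^{i,\cdot})\big]+2e^{-9L}\sum_{k=0}^D\mathcal E(y^{i,z_k}).
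\]
Let $\hat X$ be $\tilde X-1$ clipped to $[-\frac12,\frac12]$. Let $\mathcal D=\{|\tilde X-1|>\frac12\}\cup\{\mathcal E>e^{4L}\}$, so that $\Pr(\mathcal D)\lesssim\Gamma$. Then
\[
cL^{-2}\min\{b_i(\eta),1\}\le\cQ\big[\hat X(y^{i,\cdot})\big]+e^{-4L}+(2D+2)\sum_{k=0}^D\one_{\mathcal D}(y^{i,z_k}).
\]
Indeed, if no node lies in $\mathcal D$, this follows from the previous inequality because $\cQ$ annihilates constants. Otherwise the right side is at least $1$.

Apply $\E_a$. By \eqref{eq:bar} and \eqref{eq:tag}, the last sum contributes $\lesssim\Gamma$. The first term contributes $\cQ$ applied to the function $z\mapsto\E[(\bar X(a+z)-1)\hat X]$. This is also $\lesssim\Gamma$, because $|(\bar X-1)\hat X|\le Ch(\bar X-1)+Ch(\tilde X-1)$. The second bound in \eqref{eq:two} follows.\qed

\section{Expansion of $\Lambda$ at Fixed SNR}\label{app:exp}
Fix $P$, and let $x=n\mathsf C(P)+\frac12\log n+\sqrt{n\mathsf V(P)}\,z$ with $z$ bounded. Let $E$ be an independent unit exponential variable, and let $\nu=\chi_{n-1}-\sqrt n$. Let $\kappa(v)$ be the cotangent of the angular radius of a cap of measure $e^{-v}$, with $\kappa(v)=-\infty$ for $v\le0$. By \eqref{eq:cot} and \eqref{eq:F},
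\[
F(x)=\E\,\Phi\big((\sqrt n+\nu)\,\kappa(x-\log E)-\sqrt{nP}\big).
\]
We may restrict to $|\nu|,|\log E|\le\log^2n$ at a cost smaller than every power of $1/n$. Watson's lemma applied to \eqref{eq:m}, together with Stirling's formula, gives
\[
-\log p(t)\sim-\frac{n-1}2\log(1-t^2)+\frac12\log(2\pi nt^2)+\sum_{j\ge1}d_j(t)n^{-j}
\]
uniformly near $\tau_0$, with analytic $d_j$. By the implicit function theorem, the argument of $\Phi$ has an expansion in powers of $n^{-1/2}$. Its leading term is $\sqrt P\nu+\sqrt{1+P/2}\,z$, and its coefficients are polynomials in $z$, $\nu$ and $\log E$. By Stirling's formula, the density of $\nu$ is $\pi^{-1/2}e^{-\nu^2}$ times an expansion of the same kind with leading term $1$.

We expand $\Phi$ by Taylor's theorem and integrate term by term, taking one extra order to absorb powers of $\log n$. The corrections to the density have integral zero, so Gaussian integration gives
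\[
F(x)=\Phi(z)+\Phi'(z)\sum_{j=1}^kQ_j(z)n^{-j/2}+O(n^{-(k+1)/2})
\]
with polynomials $Q_j$, uniformly for bounded $z$. Solving $F(\Lambda)=\eps$ order by order and applying Theorem~\ref{thm:main} proves \eqref{eq:exp}.\qed

\end{document}
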